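\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=2.9cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}

\begin{document}

\title[Harmonic maps in every class of $\pi_6(\Sph^3)$]
{Harmonic maps from the six-sphere to the three-sphere in every homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

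\begin{abstract}
We study the harmonic map system
$$-\Delta u=|\nabla u|^2u,\qquad u:\Sph^6\to\Sph^3,$$
between round spheres. We prove that each of the twelve homotopy classes contains smooth solutions of arbitrarily large energy, which solves Yau's problem on harmonic representatives for the group $\pi_6(\Sph^3)$. The solutions concentrate along a minimal submanifold of codimension two, and across it they resemble a planar vortex. We also show that every map from a round sphere of dimension at most six to a compact Lie group with a bi-invariant metric is homotopic to a harmonic map.
\end{abstract}

\maketitle

\section{Introduction and main results}

The subject of this paper is the system
\begin{equation}\label{hm}
-\Delta u=|\nabla u|^2u\ \hbox{ in }\ \Sph^m,\qquad u:\Sph^m\to\Sph^n\subset\R^{n+1},
\end{equation}
where both spheres carry the round metric. Its smooth solutions are the \emph{harmonic maps}, that is, the critical points of the energy $\int|\nabla u|^2$. Eells and Sampson \cite{ES} proved that every map between closed manifolds is homotopic to a harmonic one when the target has nonpositive curvature. In Problem 112 of his list, Yau \cite{Y} asked whether every element of $\pi_m(\Sph^n)$ has a harmonic representative. For $m\ge3$ the infimum of the energy is zero in every class, so direct minimization gives nothing. A representative does exist after a conformal change of the metric of the domain, as shown by Eells and Ferreira \cite{EF}. The difficulty is to keep the metric round.

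For round metrics the answer is known in some families of groups. Smith \cite{S} reduced \eqref{hm} to ordinary differential equations and represented, among others, all of $\pi_n(\Sph^n)$ for $n\le7$ and $\pi_4(\Sph^3)$. Gastel \cite{G} used torus actions to treat $\pi_{n+1}(\Sph^n)$ for $n\ge3$ and $\pi_{n+2}(\Sph^n)$ for odd $n\ge5$. Very recently Fu, Hong and Wang \cite{FHW} (see also \cite{HR}) obtained all of $\pi_n(\Sph^n)$ in every dimension. After the examples of Hirst, Platt, S\'a Earp and Stein \cite{HPSS}, the group $\pi_3(\Sph^2)$ has been settled by Guo, Magliaro, Mari and Savas-Halilaj \cite{GMMS} and by Xiong \cite{X}.

Here we deal with
$$\pi_6(\Sph^3)\cong\ZZ/12,$$
the first homotopy group of $\Sph^3$ with odd torsion. The harmonic Hopf construction, studied by Smith \cite{S}, Ratto \cite{R} and Ding \cite{D}, applies to one generator of this group and to its opposite. To our knowledge, none of the other nine nontrivial classes was known to contain a harmonic map. The recent methods do not carry over directly. The maps of \cite{FHW} are homotopic to suspensions, while no nontrivial element of $\pi_6(\Sph^3)$ is a suspension \cite{T}. The regularity argument of \cite{GMMS,X} uses a circle action without fixed points on a three-dimensional domain.

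We take advantage of the finiteness of the group. If $H$ is a generator, it suffices to represent $k[H]$ for all \emph{large} integers $k$, and then \eqref{hm} can be treated as a singular perturbation problem by a Lyapunov--Schmidt reduction. The same proof covers $\Sph^5$, which we shall need later, so let $m\in\{5,6\}$. We write the points of $\Sph^m$ as
$$(p\sin t,\ q\cos t),\qquad p\in\Sph^{m-4},\quad q\in\Sph^3,\quad t\in[0,\pi/2],$$
and we define $\sigma=\sigma(p,q)\in\Sph^2\subset\R\times\CC\cong\operatorname{Im}\HH$ by
\begin{equation}\label{sigma}
\sigma:=\begin{cases}
(|q_1|^2-|q_2|^2,\ 2p\,q_1\bar q_2)&\hbox{if }m=5,\quad p\in\CC,\ q=(q_1,q_2)\in\CC^2,\\
\bar q\,p\,q&\hbox{if }m=6,\quad p\in\operatorname{Im}\HH,\ q\in\HH.
\end{cases}
\end{equation}
The Hopf construction of $\sigma$ is the continuous map
\begin{equation}\label{H}
H:\Sph^m\to\Sph^3,\qquad H:=(\cos2t,\ \sigma\sin2t),
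\end{equation}
and it generates $\pi_m(\Sph^3)$. Indeed, for $m=6$ it is the Blakers--Massey element (see \cite{DMR}). For $m=5$ it is homotopic to the composition $\Sph^5\to\Sph^4\to\Sph^3$ of two suspensions of the Hopf fibration, which generates $\pi_5(\Sph^3)\cong\ZZ/2$ (see \cite[Chapter V]{T}).

Let $\varphi$ be the longitude of $\sigma$, that is, the argument of its complex component. We look for solutions with values in $\Sph^3\subset\CC^2$ of the form
\begin{equation}\label{ansatz}
u=(v,\ f e^{ik\varphi}),\qquad v\in\CC,\quad f\in\R,
\end{equation}
where $v$ and $f$ depend only on $t$ and on the latitude of $\sigma$. The fast rotation makes $f$ expensive. Thus $f$ is negligible outside a tube of width of order $1/k$ around a submanifold of codimension two, and $v$ winds once around this tube. Our first result is the following.

\begin{theorem}\label{thm1}
Let $m\in\{5,6\}$. There exist $k_0\in\mathbb N$ and $c>0$ such that, for every integer $k\ge k_0$, there is a smooth harmonic map $u_k:\Sph^m\to\Sph^3$ of the form \eqref{ansatz} with
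$$[u_k]=k[H]\ \hbox{ in }\ \pi_m(\Sph^3)\qquad\hbox{and}\qquad\int_{\Sph^m}|\nabla u_k|^2\ge c\log k.$$
In particular, every homotopy class of maps $\Sph^6\to\Sph^3$ contains infinitely many harmonic maps, no two of which differ by isometries.
\end{theorem}

The profile across the tube is the vortex of the planar easy-plane ferromagnet. It was studied by Hang and Lin \cite{HL}, and Lin and Wei \cite{LW} glued copies of it to build traveling waves. We include proofs of the properties we use. For the nondegeneracy we follow the Fourier argument developed for the Ginzburg--Landau vortex by Mironescu \cite{Mir} and by del Pino, Felmer and Kowalczyk \cite{dPFK}. As in Ginzburg--Landau theory (see Lin and Rivi\`ere \cite{LR}), the position of the tube is decided by the volume of its core.

Since $\Sph^3=\SU(2)$, one may ask the same question for any compact Lie group as the target. In dimension at most six, the only classes which do not come from subgroups $\SU(2)$ are those coming from $\pi_5(\SU(3))\cong\ZZ$. This group is infinite, so a large parameter is no longer enough. We represent all its elements by an equivariant minimization, starting from the generator described by P\"uttmann and Rigas \cite{PR}. This gives a complete answer in these dimensions.

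\begin{theorem}\label{thm2}
Let $G$ be a compact Lie group with a bi-invariant metric and let $1\le m\le6$. Then every continuous map from the round sphere $\Sph^m$ to $G$ is homotopic to a smooth harmonic map.
\end{theorem}

\begin{remark}
Theorem \ref{thm2} includes the groups $\pi_6(\SU(3))\cong\ZZ/6$ and $\pi_6(G_2)\cong\ZZ/3$.
\end{remark}

\begin{remark}
The proof of Theorem \ref{thm1} relies on a generator whose symmetry group has orbits of codimension two. We do not know such generators for general $\pi_m(\Sph^n)$, and Yau's problem in full generality is not addressed here.
\end{remark}

Section \ref{sec2} contains the proof of Theorem \ref{thm1}. There we fix the symmetries and the approximate solution, invert the linearized operator, estimate the error and solve the reduced problem. In Section \ref{sec3} we treat $\pi_5(\SU(3))$ and prove Theorem \ref{thm2}.

\section{The case of the three-sphere}\label{sec2}

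In this section $m\in\{5,6\}$ and $k$ is a large integer. The symbols $\nabla$ and $\Delta$ without subscripts, and integrals without a domain, refer to $\Sph^m$. The dot denotes the real scalar product.

\subsection{Setting of the problem}
Set
$$a(t):=\frac2{\cos t}\quad\hbox{if }m=5,\qquad a(t):=\Big(\frac1{\sin^2t}+\frac4{\cos^2t}\Big)^{1/2}\quad\hbox{if }m=6,$$
and define $x=(x_1,x_2)$ and $\varphi$ by
$$x_1:=\int_{\pi/4}^ta(s)\,ds,\qquad\sigma=(\sin x_2,\ e^{i\varphi}\cos x_2).$$
On an open subset of $\Sph^m$ of full measure, $x$ is a submersion onto a strip $I\times(-\pi/2,\pi/2)$, where $I$ is an open interval.

For fixed $p$, the map $q\mapsto\sigma$ is a Hopf fibration, which intertwines $\Delta_{\Sph^3}$ and $4\Delta_{\Sph^2}$. For fixed $q$, the map $p\mapsto\sigma$ is an isometry of $\Sph^2$ if $m=6$, and it translates $\varphi$ if $m=5$. Hence on functions of $(x,\varphi)$ we have
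\begin{equation}\label{lap}
\Delta=a^2\big(\Delta_\omega+b^2\partial_\varphi^2\big),\qquad\Delta_\omega:=\Delta_x+\nabla_x\log\omega\cdot\nabla_x,
\end{equation}
where
$$\omega(x):=w(x_1)\cos x_2,\qquad w:=a\,\sin^{m-4}t\,\cos^3t,$$
$$b^2:=\frac1{\cos^2x_2}+\frac{\cot^2t}4\quad\hbox{if }m=5,\qquad b^2:=\frac1{\cos^2x_2}\quad\hbox{if }m=6.$$
In particular $|\nabla\varphi|=ab\ge1$. We multiply the volume of $\Sph^m$ by a constant so that
$$\int F=\int_{I\times(-\pi/2,\pi/2)}F\,a^{-2}\omega\,dx$$
for functions $F$ of $x$. The positive function $w$ tends to zero at both ends of $I$. So we can fix $\xi_-<\xi_+$ and $\delta\in(0,1/4)$ with
\begin{equation}\label{signs}
w'(\xi_-)>0>w'(\xi_+),\qquad[\xi_--4\delta,\ \xi_++4\delta]\subset I.
\end{equation}

Let $\Gamma$ be the compact group of the isometries of $\Sph^m$ that preserve $t$ and act on $(x_2,\varphi)$ by a composition of the transformations below. We let $\Gamma$ act on $(z_1,z_2)\in\CC^2$ as indicated.
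\smallskip

$\bullet$ The rotation $\varphi\mapsto\varphi+s$ acts by $(z_1,z_2)\mapsto(z_1,e^{iks}z_2)$.

$\bullet$ The reflection $\varphi\mapsto-\varphi$ acts by $(z_1,z_2)\mapsto(z_1,\bar z_2)$.

$\bullet$ The reflection $x_2\mapsto-x_2$ acts by $(z_1,z_2)\mapsto(\bar z_1,z_2)$.
\smallskip

\noindent All these transformations are induced by elements of $\Gamma$, and $\Gamma$ contains a subgroup whose orbits are the fibers of $(x,\varphi)$. For $m=6$ this is seen from the maps $(p,q)\mapsto(\pm gp\bar g,\,gqg')$ with unit quaternions $g,g'$. For $m=5$ one uses the rotations of $p,q_1,q_2$, complex conjugation, and $(q_1,q_2)\mapsto(\bar q_2,\bar q_1)$.

We call \emph{symmetric} the $\Gamma$-equivariant maps $F:\Sph^m\to\CC^2$. They are the maps
$$F=\big(F_1(x)+iF_2(x),\ F_3(x)e^{ik\varphi}\big)$$
with real $F_j$, where $F_1,F_3$ are even and $F_2$ is odd in $x_2$. We associate with $F$ the map $\hat F:=(F_1+iF_2,F_3)$ from the strip to $\CC\times\R$. With $e:=(0,1)\in\CC\times\R$, formula \eqref{lap} gives
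\begin{equation}\label{hat}
\widehat{\Delta F}=a^2\big(\Delta_\omega\hat F-k^2b^2F_3\,e\big),\qquad|\nabla F|^2=a^2\big(|\nabla_x\hat F|^2+k^2b^2F_3^2\big).
\end{equation}
At the scale $1/k$, system \eqref{hm} therefore leads to the limit problem
\begin{equation}\label{limit}
\Delta_yM-M_3\,e+\lambda M=0,\qquad\lambda:=|\nabla_yM|^2+M_3^2,\qquad M:\R^2\to\Sph^2.
\end{equation}
We write $y=\rho e^{i\vartheta}$. The map $M=(e^{i\vartheta}\sin\alpha(\rho),\cos\alpha(\rho))$ solves \eqref{limit} away from the origin if
\begin{equation}\label{ode}
\alpha''+\frac{\alpha'}\rho=\Big(\frac1{\rho^2}-1\Big)\sin\alpha\cos\alpha.
\end{equation}

\begin{proposition}\label{profile}
Equation \eqref{ode} has a solution with $\alpha(0)=0$, $\alpha(\infty)=\pi/2$ and $\alpha'>0$ in $(0,\infty)$. The corresponding map $M$ is smooth in $\R^2$, and
\begin{equation}\label{decay}
\cos\alpha+|\alpha'|+|\alpha''|+|\alpha'''|\le Ce^{-\rho/2}.
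\end{equation}
\end{proposition}

\begin{proof}
We minimize in $H^1_{loc}(0,\infty)$ the nonnegative functional
$$\int_0^1\Big(\alpha'^2+\frac{\sin^2\alpha}{\rho^2}+\cos^2\alpha\Big)\rho\,d\rho+\int_1^\infty\Big(\alpha'^2+\Big(1-\frac1{\rho^2}\Big)\cos^2\alpha\Big)\rho\,d\rho.$$
Any competitor can be folded into $[0,\pi/2]$ without changing its energy. So a minimizer with values in this interval exists, and it solves \eqref{ode}. Since its energy is finite, $\sin^2\alpha$ has bounded variation, with limit $0$ at the origin and $1$ at infinity. Uniqueness for the Cauchy problem gives $0<\alpha<\pi/2$.

By \eqref{ode}, the function $\rho\alpha'$ increases strictly in $(0,1)$ and decreases strictly in $(1,\infty)$. Its limits at both ends vanish because $\int_0^\infty\alpha'^2\rho\,d\rho<\infty$. Hence $\alpha'>0$. The map $M$ is a continuous $H^1_{loc}$ solution of \eqref{limit} in $\R^2\setminus\{0\}$. It is then a weak solution in $\R^2$, and it is smooth by the regularity of continuous weak solutions (see \cite{He}). Finally, $\gamma:=\pi/2-\alpha$ satisfies $\gamma''+\gamma'/\rho\ge\gamma/4$ for large $\rho$. The maximum principle gives $\gamma\le Ce^{-\rho/2}$, and the bounds on the derivatives follow from \eqref{ode}.
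\end{proof}

We place the vortex at the point $(\xi,0)$, with $\xi\in[\xi_-,\xi_+]$. From now on all constants are independent of $\xi$ and $k$. Put
$$\eps:=\frac1{k\,b(\xi,0)},\qquad\Lambda:=\log\frac1\eps,\qquad x-(\xi,0)=\eps y=re^{i\vartheta},\qquad\rho=\frac r\eps.$$
We denote by $D$ both the disc $\{r<2\delta\}$ and its preimage in $\Sph^m$. In $D$ the functions $a,b,\omega$ are uniformly smooth and bounded away from zero. We shall use the Lipschitz weight
$$d:=\eps+r\ \hbox{ in }D,\qquad d:=\eps+2\delta\ \hbox{ in }\Sph^m\setminus D,$$
which satisfies
\begin{equation}\label{intd}
\int d^{-2}\le C\Lambda,\qquad\int d^{-3}\le\frac C\eps.
\end{equation}

Fix a smooth even function $\chi:\R\to[0,1]$ with $\chi(s)=1$ for $|s|\le\delta$ and $\chi(s)=0$ for $|s|\ge2\delta$. Define
$$\alpha_\eps:=\chi(r)\alpha(\rho)+(1-\chi(r))\frac\pi2\ \hbox{ in }D,\qquad\alpha_\eps:=\frac\pi2\ \hbox{ in }\Sph^m\setminus D.$$
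Next we extend the angle $\vartheta$. Let $\ell$ be a smooth odd function which is positive in $(0,\pi/2]$, constant near $\pi/2$, and equal to the identity in $[0,1/2]$. Set
$$\Theta:=\arg\Big(x_1-\xi+i\,\chi\Big(\frac{x_1-\xi}2\Big)\ell(x_2)\Big).$$
Then $\Theta=\vartheta$ in $D$. Moreover $e^{i\Theta}$ depends only on $t$ near $x_2=\pm\pi/2$, and it is constant near $t=0$ and near $t=\pi/2$. So it is smooth in $\Sph^m\setminus\{r=0\}$.

The function $\sin^2\alpha_\eps\,\Delta\Theta$ is smooth on the whole sphere, since $\rho^{-2}\sin^2\alpha(\rho)$ is a smooth function of $y$. It is odd in $x_2$, so it has zero mean. Let $h$ be the solution with zero mean of
\begin{equation}\label{eqh}
-\Delta h=\sin^2\alpha_\eps\,\Delta\Theta\quad\hbox{in }\Sph^m.
\end{equation}
By uniqueness, $h$ is a function of $x$ which is odd in $x_2$. Our approximate solution is the smooth symmetric map
\begin{equation}\label{U}
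U:=\big(e^{i\Phi}\sin\alpha_\eps,\ e^{ik\varphi}\cos\alpha_\eps\big),\qquad\Phi:=\Theta+h.
\end{equation}
If $\mathcal R_h$ denotes multiplication by $e^{ih}$ in the first factor of $\CC\times\R$, then $\hat U=\mathcal R_hM(y)$ for $r\le\delta$.

\begin{proposition}\label{approx}
The class of $U$ in $\pi_m(\Sph^3)$ is $\pm k[H]$. Moreover, with $\beta:=w'(\xi)/w(\xi)$,
\begin{equation}\label{gradh}
\nabla_xh=\Big(0,\ \frac\beta2\log d\Big)+\cO(1)\quad\hbox{in }D,
\end{equation}
and
\begin{equation}\label{boundsU}
|\nabla h|+|\Delta h|+|\nabla U|\le\frac Cd,\qquad|\Delta U|\le\frac C{d^2}\qquad\hbox{in }\Sph^m.
\end{equation}
\end{proposition}

\begin{proof}
Replacing $h$ by $sh$, $0\le s\le1$, we deform $U$ into $g\circ H$. Here $g:\Sph^3\to\Sph^3$ is given by \eqref{U} with $h=0$, in the coordinates $(x,\varphi)$ that \eqref{H} induces on $\Sph^3$. The preimage $g^{-1}(0,1)$ consists of the $k$ points where $r=0$ and $e^{ik\varphi}=1$. Near each of them $g$ is a homeomorphism, and they are permuted by rotations which leave $g$ invariant. So $\deg g=\pm k$, and $g$ is homotopic to the power $z\mapsto z^{\pm k}$ of the group $\Sph^3$. Since the pointwise product induces the sum in $\pi_m(\Sph^3)$, we get $[U]=\pm k[H]$.

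The right-hand side of \eqref{eqh} is bounded by $C/d$, hence it is bounded in $L^{3/2}(\Sph^m)$. By elliptic estimates, $h$ is bounded in $W^{2,3/2}(\Sph^m)$, and in $C^1$ outside $\{r<\delta\}$. As a function on the planar disc $D$, it is bounded in $W^{2,3/2}(D)\subset W^{1,6}(D)\subset L^\infty(D)$. Since $\nabla_x\log\omega=(\beta,0)+\cO(r)$, equation \eqref{eqh} reads
$$\Delta_xh=\beta\,\frac{x_2}{r^2}\sin^2\alpha_\eps+\cO(1+|\nabla_xh|)\quad\hbox{in }D.$$
The function $h_0:=\frac\beta4x_2\log(r^2+\eps^2)$ satisfies
$$\Delta_xh_0=\beta x_2\Big(\frac1{r^2+\eps^2}+\frac{\eps^2}{(r^2+\eps^2)^2}\Big)=\beta\,\frac{x_2}{r^2}\sin^2\alpha_\eps+\cO\Big(\frac{\eps^2}{d^3}\Big).$$
Thus $\Delta_x(h-h_0)$ is the sum of a term bounded in $L^6(D)$ and a term $\cO(\eps^2d^{-3})$. The convolution of each of them with $1/|x|$ is uniformly bounded. Therefore $|\nabla_x(h-h_0)|\le C$ for $r\le\delta$, which proves \eqref{gradh}. The bounds \eqref{boundsU} now follow from \eqref{hat}, \eqref{decay} and \eqref{eqh}.
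\end{proof}

By a \emph{field} we mean a symmetric map $V$ with $V\cdot U=0$. Away from $r=0$ we can write
\begin{equation}\label{frame}
\hat V=Ae_1+Be_2,\qquad e_1:=(e^{i\Phi}\cos\alpha_\eps,-\sin\alpha_\eps),\quad e_2:=(ie^{i\Phi},0),
\end{equation}
with $A$ even and $B$ odd in $x_2$. We seek a solution of \eqref{hm} as
\begin{equation}\label{u}
u=s_VU+V,\qquad s_V:=\sqrt{1-|V|^2},
\end{equation}
where $V$ is a small field. Let $\Pi$ be the pointwise orthogonal projection onto $U^\perp$. The vector $\Delta u+|\nabla u|^2u$ is orthogonal to $u$, and $\Pi$ is injective on $u^\perp$. So \eqref{hm} is equivalent to $\Pi(\Delta u+|\nabla u|^2u)=0$, that is,
\begin{equation}\label{eqV}
\cL V+\cE+\cN(V)=0,
\end{equation}
where the linear operator, the error and the nonlinear term are
$$\cL V:=\Pi\Delta V+|\nabla U|^2V,\qquad\cE:=\Delta U+|\nabla U|^2U,$$
$$\cN(V):=(s_V-1)\cE+2\nabla s_V\cdot\nabla U+\big(|\nabla u|^2-|\nabla U|^2\big)V.$$
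All three are fields. We use the norms
$$\|V\|_*:=\sup_{\Sph^m}\big(|V|+d|\nabla V|\big),\qquad\|F\|_{**}:=\sup_{\Sph^m}d^2|F|,\qquad\|V\|^2:=\int\Big(|\nabla V|^2+\frac{|V|^2}{d^2}\Big).$$

\subsection{The invertibility of the linear operator $\cL$}
We begin with the limit problem. Let $\mathcal H$ be the space of maps $W=(W_1+iW_2,W_3)$ on $\R^2$ such that $W\cdot M=0$, $W_1$ and $W_3$ are even and $W_2$ is odd in $y_2$, and
$$\int_{\R^2}\Big(|\nabla_yW|^2+W_3^2+\frac{|W|^2}{(1+\rho)^2}\Big)dy<\infty.$$
Since $\lambda\le C(1+\rho)^{-2}$, the form
$$Q_\infty(W):=\int_{\R^2}\big(|\nabla_yW|^2+W_3^2-\lambda|W|^2\big)dy$$
is continuous on $\mathcal H$.

\begin{proposition}\label{nondeg}
If $W\in\mathcal H$ and $Q_\infty(W)\le0$, then $W$ is a multiple of $Z_0:=\partial M/\partial y_1$.
\end{proposition}

\begin{proof}
Write $W=A\,(e^{i\vartheta}\cos\alpha,-\sin\alpha)+B\,(ie^{i\vartheta},0)$ and expand
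$$A=\sum_{j\ge0}f_j(\rho)\cos j\vartheta,\qquad B=-\sum_{j\ge1}g_j(\rho)\sin j\vartheta.$$
For $Z_0$ only the mode $j=1$ occurs, with the positive coefficients $f_*:=\alpha'$ and $g_*:=\rho^{-1}\sin\alpha$.

Suppose first that $W$ is smooth with compact support in $\R^2\setminus\{0\}$. A direct computation gives $Q_\infty(W)=2\pi Q_0(f_0,0)+\pi\sum_{j\ge1}Q_j(f_j,g_j)$, where
$$Q_j(f,g):=\int_0^\infty\Big(f'^2+g'^2+\frac{j^2(f^2+g^2)-4jfg\cos\alpha}{\rho^2}+P_1f^2+P_2g^2\Big)\rho\,d\rho,$$
$P_1:=(\rho^{-2}-1)\cos2\alpha$ and $P_2:=\rho^{-2}-\lambda$. From \eqref{ode} we obtain the identities
$$(-\Delta_y+P_1)\sin2\alpha=4\alpha'^2\sin2\alpha,$$
$$\Big(-\Delta_y+\frac1{\rho^2}+P_1\Big)f_*=\frac{2\cos\alpha}{\rho^2}\,g_*,\qquad\Big(-\Delta_y+\frac1{\rho^2}+P_2\Big)g_*=\frac{2\cos\alpha}{\rho^2}\,f_*.$$
We multiply them by $f^2/\sin2\alpha$, $f^2/f_*$ and $g^2/g_*$ respectively and integrate by parts. This yields
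$$Q_0(f,0)\ge\int_0^\infty4\alpha'^2f^2\rho\,d\rho,$$
$$Q_1(f,g)=\int_0^\infty\Big[f_*^2\Big|\Big(\frac f{f_*}\Big)'\Big|^2+g_*^2\Big|\Big(\frac g{g_*}\Big)'\Big|^2+\frac{2f_*g_*\cos\alpha}{\rho^2}\Big(\frac f{f_*}-\frac g{g_*}\Big)^2\Big]\rho\,d\rho.$$
For $j\ge2$ we then have
$$Q_j(f,g)\ge Q_j(f,g)-Q_1(f,g)\ge(j-1)^2\int_0^\infty\frac{f^2+g^2}\rho\,d\rho.$$
So $Q_\infty(W)$ is bounded below by a sum of nonnegative integrals. The maps just considered are dense in $\mathcal H$, because a point has zero capacity in the plane. By Fatou's lemma the lower bound holds in all of $\mathcal H$. If $Q_\infty(W)\le0$, all the modes $j\ne1$ vanish and $f_1/f_*=g_1/g_*$ is constant.
\end{proof}

We transplant $Z_0$ to the sphere by defining the fields $Z$ and $Y$, which vanish outside $D$, as
\begin{equation}\label{Z}
\hat Z:=\chi(r)\Big(\alpha'(\rho)\cos\vartheta\ e_1-\frac{\sin\alpha(\rho)}\rho\sin\vartheta\ e_2\Big),\qquad Y:=\frac{\chi(\rho)}{\eps^2}\,Z.
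\end{equation}
They are smooth, since $\hat Z=\mathcal R_hZ_0(y)$ for $r\le\delta$. By scaling,
\begin{equation}\label{ZY}
|Z|\le\frac{C\eps}d,\qquad\|Y\|_{**}+\|\eps^2Y\|\le C,\qquad\int Y\cdot Z\ge\eps^2\int|Y|^2\ge\frac1C.
\end{equation}

\begin{proposition}\label{linear}
Let $k$ be large. For every continuous field $F$ there exist a unique $H^1$ field $V$ and a unique $c\in\R$ such that
\begin{equation}\label{linpb}
\cL V=F+cY,\qquad\int V\cdot Y=0.
\end{equation}
Moreover $V\in W^{2,s}(\Sph^m)$ for all $s<\infty$, and
\begin{equation}\label{linest}
\|V\|_*+|c|\le C\Lambda^{1/2}\|F\|_{**}.
\end{equation}
\end{proposition}

\begin{proof}
The quadratic form of $-\cL$ is $\int\mathfrak q(V)$, where $\mathfrak q(V):=|\nabla V|^2-|\nabla U|^2|V|^2$.

\smallskip\noindent\textbf{Step 1.} Let $\Omega_R:=\Sph^m\setminus\{\rho<R\}$. We claim that there are $R_0\ge1$ and $c_0\in(0,1)$ such that, if $R_0\le R\le\delta/\eps$, every $H^1$ field satisfies
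\begin{equation}\label{outer}
\int_{\Omega_R}\mathfrak q(V)\ge c_0\int_{\Omega_R}\Big(|\nabla V|^2+\frac{|V|^2}{d^2}\Big).
\end{equation}
In the frame \eqref{frame} we have, almost everywhere,
\begin{align*}
|\nabla V|^2={}&|\nabla A-B\cos\alpha_\eps\nabla\Phi|^2+|\nabla B+A\cos\alpha_\eps\nabla\Phi|^2\\
&+|A\nabla\alpha_\eps+B\sin\alpha_\eps\nabla\Phi|^2+k^2|\nabla\varphi|^2A^2\sin^2\alpha_\eps,\\
|\nabla U|^2={}&|\nabla\alpha_\eps|^2+|\nabla\Phi|^2\sin^2\alpha_\eps+k^2|\nabla\varphi|^2\cos^2\alpha_\eps.
\end{align*}
The two terms $B^2|\nabla\Phi|^2\sin^2\alpha_\eps$ cancel in $\mathfrak q(V)$. In $\Omega_R$, by \eqref{decay} and \eqref{boundsU},
$$\cos\alpha_\eps\le\frac CR,\qquad|\nabla\alpha_\eps|+k|\nabla\varphi|\cos\alpha_\eps\le\frac C{Rd},\qquad|\nabla\Phi|\le\frac Cd,\qquad\frac1d\le\frac{Ck}R.$$
Hence, setting $\mathfrak p:=|\nabla A|^2+|\nabla B|^2+k^2|\nabla\varphi|^2A^2$, we get
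$$|\mathfrak q(V)-\mathfrak p|\le\frac CR\Big(\mathfrak p+\frac{B^2}{d^2}\Big)\quad\hbox{in }\Omega_R.$$
Since $B$ is odd in $x_2$, it has zero mean on each circle $\{r=\hbox{const}\}$ of $D$ and on the connected domain $\Sph^m\setminus\{r\le\delta\}$. The inequalities of Wirtinger and Poincar\'e give
$$\int_{\Omega_R}\frac{B^2}{d^2}\le C\int_{\Omega_R}|\nabla B|^2,$$
with $C$ independent of $R$. So for large $R$ we have $\int_{\Omega_R}\mathfrak q(V)\ge\frac12\int_{\Omega_R}\mathfrak p\ge C^{-1}\int_{\Omega_R}d^{-2}|V|^2$. As $|\nabla V|^2\le\mathfrak q(V)+Cd^{-2}|V|^2$, the claim follows.

\smallskip\noindent\textbf{Step 2.} We show that, for large $k$,
\begin{equation}\label{coercive}
\int\mathfrak q(V)\ge\frac1C\|V\|^2\qquad\hbox{for all $H^1$ fields with }\int V\cdot Y=0.
\end{equation}
Otherwise there are $k_n\to\infty$, $\xi_n\to\xi$ and fields $V_n$ satisfying the constraint, with $\|V_n\|=1$ and $\limsup\int\mathfrak q(V_n)\le0$. For $|y|\le\delta/\eps_n$ define
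$$W^n(y):=\big(\mathcal R_{-h}\hat V_n\big)\big((\xi_n,0)+\eps_ny\big).$$
Then $W^n\cdot M=0$. By \eqref{hat} and \eqref{boundsU}, a subsequence converges weakly in $H^1_{loc}$ and strongly in $L^2_{loc}$ to some $W\in\mathcal H$. By \eqref{gradh}, $\eps_n\nabla_xh\to0$ uniformly. So lower semicontinuity and \eqref{outer} give, for every $R\ge R_0$,
$$w(\xi)\int_{|y|<R}\big(|\nabla_yW|^2+W_3^2-\lambda|W|^2\big)dy\le\liminf_{n\to\infty}\int_{\{\rho<R\}}\mathfrak q(V_n)\le0.$$
Letting $R\to\infty$ we find $Q_\infty(W)\le0$, and $W$ is a multiple of $Z_0$ by Proposition \ref{nondeg}. The constraint passes to the limit as $\int_{\R^2}\chi(\rho)\,W\cdot Z_0\,dy=0$. Hence $W=0$.

It follows that $\int_{\{\rho<R_0\}}d^{-2}|V_n|^2\to0$, and so
$$\int_{\{\rho<R_0\}}\mathfrak q(V_n)=\int_{\{\rho<R_0\}}\Big(|\nabla V_n|^2+\frac{|V_n|^2}{d^2}\Big)+o(1).$$
Adding \eqref{outer} with $R=R_0$ we obtain $\int\mathfrak q(V_n)\ge c_0+o(1)$, a contradiction.

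\smallskip\noindent\textbf{Step 3.} By \eqref{coercive} and the Lax--Milgram theorem, there is a unique pair $(V,c)$ which satisfies \eqref{linpb} when tested against fields. Averaging over $\Gamma$ shows that the equation holds against all test maps orthogonal to $U$. We test with $V$ and use \eqref{intd}, and then we test with $\eps^2Y$ and use \eqref{ZY}. The result is
\begin{equation}\label{energy}
\|V\|+|c|\le C\Lambda^{1/2}\|F\|_{**}.
\end{equation}
Since $\Delta(U\cdot V)=0$, the equation is the elliptic system
$$\Delta V+(2\nabla U\cdot\nabla V+\Delta U\cdot V)\,U+|\nabla U|^2V=F+cY,$$
so $V\in W^{2,s}$ for all $s<\infty$.

Given $P\in\Sph^m$, let $\mathcal B$ be the ball with center $P$ and radius $\kappa d(P)$, where $\kappa$ is a small constant. By \eqref{boundsU}, the system has uniformly bounded coefficients when $\mathcal B$ is rescaled to unit size. The interior estimates give
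$$|V(P)|+d(P)|\nabla V(P)|\le C\Big(\frac1{|\mathcal B|}\int_{\mathcal B}|V|^2\Big)^{1/2}+C\|F+cY\|_{**}.$$
The mean value on the right is at most $C\|V\|^2$. This is clear if $d(P)\ge\delta$. If $d(P)<\delta$, we use that $|V|$ is a function of $x$ and that $x$ is a uniform submersion in $D$. The mean is then bounded by $C$ times the mean of $|V|^2$ over a planar disc of radius $C\kappa d(P)$, on which $d$ is comparable to $d(P)$. The latter is at most $C\int d^{-2}|V|^2$. Now \eqref{linest} follows from \eqref{energy}.
\end{proof}

\subsection{The size of the error term $\cE$}

\begin{proposition}\label{error}
The error vanishes outside $D$. In $D$, with $\alpha=\alpha(\rho)$,
\begin{equation}\label{expE}
a^{-2}\hat\cE=\frac{\beta\Lambda}\eps\cos\alpha\,\Big(\frac{\sin\alpha}\rho\cos\vartheta\ e_1-\alpha'\sin\vartheta\ e_2\Big)+\cO\Big(\frac{e^{-\rho/4}}\eps\Big).
\end{equation}
Moreover,
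\begin{equation}\label{sizeE}
\|\cE\|_{**}+\|\cL Z\|_{**}\le C\eps\Lambda.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{hat} we have $a^{-2}\hat\cE=E_1e_1+E_2e_2$, where
\begin{align*}
E_1&=\Delta_\omega\alpha_\eps-\sin\alpha_\eps\cos\alpha_\eps\big(|\nabla_x\Phi|^2-k^2b^2\big),\\
E_2&=\sin\alpha_\eps\,\Delta_\omega\Phi+2\cos\alpha_\eps\,\nabla_x\alpha_\eps\cdot\nabla_x\Phi.
\end{align*}
Equation \eqref{eqh} says that $\Delta_\omega\Phi=\cos^2\alpha_\eps\,\Delta_\omega\Theta$. Hence $\cE=0$ outside $D$. For $\delta\le r\le2\delta$, both $\hat\cE$ and the main term in \eqref{expE} are $\cO(\eps^{-2}e^{-\rho/2})$, and this is absorbed by the remainder because $\rho\ge\delta/\eps$. For $r\le\delta$ we use \eqref{ode} and get
\begin{align*}
E_1&=\nabla_x\log\omega\cdot\nabla_x\alpha_\eps-\sin\alpha\cos\alpha\,\big(2\nabla_x\vartheta\cdot\nabla_xh+|\nabla_xh|^2+\eps^{-2}-k^2b^2\big),\\
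E_2&=\sin\alpha\cos^2\alpha\ \nabla_x\log\omega\cdot\nabla_x\vartheta+2\cos\alpha\,\nabla_x\alpha_\eps\cdot\nabla_xh.
\end{align*}
Here $k^2b^2-\eps^{-2}=\cO(\rho/\eps)$, and by \eqref{gradh}
$$\nabla_xh=\Big(0,-\frac{\beta\Lambda}2\Big)+\cO(\log(2+\rho)),\qquad|\nabla_xh|\le C\Lambda.$$
Since $\partial_{x_2}\vartheta=(\eps\rho)^{-1}\cos\vartheta$ and $\partial_{x_2}\alpha_\eps=\eps^{-1}\alpha'\sin\vartheta$, the two terms which are linear in $\nabla_xh$ produce the main term in \eqref{expE}. By \eqref{decay}, everything else is $\cO(\eps^{-1}e^{-\rho/4})$. The bound for $\|\cE\|_{**}$ follows, because $d=\eps(1+\rho)$ in $D$.

We turn to $\cL Z$. By \eqref{hat}, $a^{-2}\widehat{\cL Z}$ is the component orthogonal to $\hat U$ of
\begin{equation}\label{LZ}
\Delta_\omega\hat Z-k^2b^2Z_3\,e+\big(|\nabla_x\hat U|^2+k^2b^2U_3^2\big)\hat Z.
\end{equation}
For $\delta\le r\le2\delta$ this is $\cO(\eps)$, since $Z_3$ and $U_3$ are exponentially small there. For $r\le\delta$ we compare \eqref{LZ} with
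$$\eps^{-2}\mathcal R_h\big(\Delta_yZ_0-(Z_0)_3\,e+\lambda Z_0\big).$$
Differentiating \eqref{limit} shows that this vector is parallel to $\hat U$. We have $|Z_0|\le C\eps/d$, $|\nabla_xZ_0|\le C\eps/d^2$ and $|\nabla_xM|\le C/d$. So the difference between the two expressions is at most
$$C\big(1+|\nabla_xh|\big)\frac\eps{d^2}+C\big(|\nabla_xh|^2+|\Delta_\omega h|\big)\frac\eps d+C\frac\rho\eps e^{-\rho/2}\le C\frac{\eps\Lambda}{d^2},$$
where we used $|\nabla_xh|\le C\min\{\Lambda,1/d\}$. This proves \eqref{sizeE}.
\end{proof}

We can now solve \eqref{eqV} up to a multiple of $Y$.

\begin{proposition}\label{nonlinear}
For large $k$ and every $\xi\in[\xi_-,\xi_+]$ there exist a unique $C^1$ field $V$ with $\|V\|_*\le k^{-1/2}$ and a unique $c(\xi)\in\R$ such that
\begin{equation}\label{projected}
\cL V+\cE+\cN(V)=c(\xi)Y,\qquad\int V\cdot Y=0.
\end{equation}
Moreover $\|V\|_*\le C\eps\Lambda^{3/2}$, and the function $\xi\mapsto c(\xi)$ is continuous.
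\end{proposition}

\begin{proof}
We have $\cN(0)=0$. By \eqref{boundsU}, if $\|V\|_*,\|\tilde V\|_*\le1/2$ then
\begin{equation}\label{N}
\|\cN(V)-\cN(\tilde V)\|_{**}\le C\big(\|V\|_*+\|\tilde V\|_*\big)\|V-\tilde V\|_*.
\end{equation}
Let $\mathcal T$ be the operator $F\mapsto V$ of Proposition \ref{linear}. On the ball $\|V\|_*\le k^{-1/2}$, the map $V\mapsto-\mathcal T(\cE+\cN(V))$ has Lipschitz constant at most $C\Lambda^{1/2}k^{-1/2}$. Its values have norm at most $C\Lambda^{1/2}(\eps\Lambda+k^{-1})\le C\eps\Lambda^{3/2}$. For large $k$ it is therefore a contraction of the ball, which gives existence, uniqueness and the estimate.

For fixed $k$, the maps $U$, $\cE$ and $Y$ depend continuously on $\xi$ in $C^2(\Sph^m)$. By elliptic regularity the pairs $(V,c)$ stay in a compact subset of $C^1\times\R$. If $\xi_n\to\xi$, any limit of the corresponding pairs solves \eqref{projected} at $\xi$ and lies in the same closed ball. Uniqueness then implies continuity.
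\end{proof}

\subsection{The reduced problem}
It remains to choose the position of the vortex so that $c(\xi)=0$.

\begin{proposition}\label{reduced}
Uniformly for $\xi\in[\xi_-,\xi_+]$,
\begin{equation}\label{red}
c(\xi)\int Y\cdot Z=\pi\,w'(\xi)\,\eps\Lambda+\cO(\eps).
\end{equation}
\end{proposition}

\begin{proof}
We test \eqref{projected} with $Z$ and use that $\cL$ is symmetric:
$$c(\xi)\int Y\cdot Z=\int\cE\cdot Z+\int V\cdot\cL Z+\int\cN(V)\cdot Z.$$
By \eqref{intd}, \eqref{ZY}, \eqref{sizeE} and \eqref{N},
$$\Big|\int V\cdot\cL Z\Big|\le C\eps\Lambda^2\|V\|_*\le C\eps^2\Lambda^{7/2},\qquad\Big|\int\cN(V)\cdot Z\Big|\le C\|V\|_*^2\int\frac\eps{d^3}\le C\eps^2\Lambda^3.$$
In the first integral we insert \eqref{Z} and \eqref{expE}, and we use $\omega=w(\xi)+\cO(\eps\rho)$. This gives
$$\int\cE\cdot Z=w(\xi)\,\beta\,\eps\Lambda\int_0^{2\pi}\!\!\int_0^\infty\alpha'\sin\alpha\cos\alpha\,d\rho\,d\vartheta+\cO(\eps)=\pi\,w'(\xi)\,\eps\Lambda+\cO(\eps),$$
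and \eqref{red} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By \eqref{signs}, \eqref{ZY} and \eqref{red}, we have $c(\xi_-)>0>c(\xi_+)$ for large $k$. So $c(\xi_k)=0$ for some $\xi_k\in(\xi_-,\xi_+)$. The corresponding map $u_k$ in \eqref{u} solves \eqref{hm} and belongs to $W^{2,s}$ for all $s<\infty$, hence it is smooth. It is symmetric, so it has the form \eqref{ansatz}.

Since $u_k$ is uniformly close to $U$, Proposition \ref{approx} gives $[u_k]=\pm k[H]$. Conjugating the first component reverses this sign, so we may assume that $[u_k]=k[H]$.

The phase $\Phi$ increases by $2\pi$ along each circle $\{r=\hbox{const}\}$ of $D$. Therefore
$$\int|\nabla U|^2\ge\frac1C\int_{\eps<r<\delta}|\nabla_x\Phi|^2dx\ge\frac1C\log\frac\delta\eps.$$
On the other hand $\int|\nabla(u_k-U)|^2\le C\Lambda\|V\|_*^2\to0$. This proves the lower bound for the energy. Finally, $[H]$ generates a finite group, so every class equals $k[H]$ for infinitely many $k\ge k_0$. Maps with different energies do not differ by isometries.
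\end{proof}

\begin{remark}
By \eqref{red}, $w'(\xi_k)=\cO(1/\log k)$. For $m=6$ we have $w^2=s(1-s)^2(1+3s)$ with $s=\sin^2t$, and the only critical point is $s=(3+\sqrt{57})/24$. The volume of a fiber of $x$ is proportional to $\omega$. So the cores of the vortices converge to the fiber of largest volume, which is a minimal submanifold of $\Sph^6$ diffeomorphic to $\Sph^3\times\Sph^1$.
\end{remark}

\section{The general case of a compact Lie group}\label{sec3}

We first consider $\SU(3)$, with the metric induced by $|X|^2=\operatorname{tr}XX^*$. By \cite[Theorem 2.1]{PR}, the group $\pi_5(\SU(3))\cong\ZZ$ is generated by
$$\eta(z):=zz^T+\begin{pmatrix}0&-\bar z_3&\bar z_2\\ \bar z_3&0&-\bar z_1\\-\bar z_2&\bar z_1&0\end{pmatrix},\qquad z\in\Sph^5\subset\CC^3,$$
and $\eta(Sz)=S\eta(z)S^T$ for all $S\in\SU(3)$. For any integer $k\ge1$, the class $k[\eta]$ contains the map
$$\eta_k(z):=\eta\Big(\frac{(-z_1^k,z_2,z_3)}{|(-z_1^k,z_2,z_3)|}\Big).$$
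This map is equivariant for the group
$$K:=\big\{(e^{i\theta},S')\in\mathrm U(1)\times\mathrm U(2):\ \det S'=e^{-ik\theta}\big\},$$
which acts linearly on $\CC\times\CC^2$, and on $\SU(3)$ by $X\mapsto SXS^T$ with $S:=\operatorname{diag}(e^{ik\theta},S')$. Each orbit in $\Sph^5$ contains exactly one point $\gamma(t):=(\cos t,\sin t,0)$ with $0\le t\le\pi/2$. The stabilizer of $\gamma(t)$ is trivial for $0<t<\pi/2$.

Let $J:=\operatorname{diag}(-1,-1,1)$ and, for $\nu\in\Sph^2\subset\R^3$, let
$$X(\nu):=(2\nu\nu^T-\mathrm{Id})J\in\mathrm{SO}(3).$$
A path $\nu:(0,\pi/2)\to\Sph^2$ determines a $K$-equivariant map $u_\nu$ on $\{0<t<\pi/2\}$ by $u_\nu(\gamma(t)):=X(\nu(t))$. One checks that
$$\eta(-\cos s,\sin s,0)=X\Big(\frac{(\sin s,\cos s,1)}{\sqrt2}\Big).$$
Thus $\eta_k$ corresponds to a path from $\nu^0:=(0,1,1)/\sqrt2$ to $\nu^1:=(1,0,1)/\sqrt2$ which lies in the spherical triangle
$$\mathsf T:=\{\nu\in\Sph^2:\ 0\le\nu_1\le\nu_3,\ \nu_2\ge0\}.$$
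In particular $X(\nu^0)$ and $X(\nu^1)$ are fixed by the stabilizers of $\gamma(0)$ and $\gamma(\pi/2)$. Since $\mathsf T$ is contractible, \emph{every continuous path in $\mathsf T$ from $\nu^0$ to $\nu^1$ defines a continuous map $u_\nu:\Sph^5\to\SU(3)$ in the class $k[\eta]$.}

\begin{proposition}\label{su3}
Every element of $\pi_5(\SU(3))$ contains a smooth harmonic map.
\end{proposition}

\begin{proof}
Constant maps and reflections of $\Sph^5$ reduce the problem to the classes $k[\eta]$ with $k\ge1$.

\smallskip\noindent\textbf{Step 1.} We compute the reduced equation. Put $s_j:=\nu_j^2$ and $X=X(\nu)$. The direction $\partial_t$ contributes $8|\nu'|^2$ to $|\nabla u_\nu|^2$ at $\gamma(t)$. The direction $(i,0,0)$ corresponds to the generator $ik\operatorname{diag}(1,0,-1)$. It contributes $k^2/\cos^2t$ times
$$4X_{11}^2+4X_{33}^2+X_{12}^2+X_{21}^2+X_{23}^2+X_{32}^2=8s_2+8(s_1-s_3)^2.$$
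The other three directions come from $\mathfrak{su}(2)$. Its Casimir operator equals $3$ on the two off-diagonal blocks of $X$, equals $8$ on the symmetric part of the lower $2\times2$ block, and vanishes on the rest. So these directions contribute $1/\sin^2t$ times
$$24s_1(1-s_1)+8(1-2s_2)^2+8(1-2s_3)^2=24s_1-8s_1^2+16(s_2-s_3)^2.$$
Hence the energy of $u_\nu$ is a constant multiple of
$$\mathcal J(\nu):=\int_0^{\pi/2}\Big(|\nu'|^2+\frac{\mathcal F(\nu)}{\sin^2t}+\frac{k^2\mathcal G(\nu)}{\cos^2t}\Big)\mu\,dt,\qquad\mu:=\sin^3t\cos t,$$
where
$$\mathcal F:=3s_1-s_1^2+2(s_2-s_3)^2,\qquad\mathcal G:=s_2+(s_1-s_3)^2.$$
If $D_t$ is the covariant derivative in $\Sph^2$, the Euler--Lagrange equation is
\begin{equation}\label{EL}
D_t(\mu\nu')=\frac\mu2\Big(\frac{\operatorname{grad}\mathcal F}{\sin^2t}+\frac{k^2\operatorname{grad}\mathcal G}{\cos^2t}\Big).
\end{equation}

Solutions of \eqref{EL} give harmonic maps on $\{0<t<\pi/2\}$. Indeed, $X(\nu)$ is real and $JX(\nu)J=X(\nu)^T$, so that
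$$u_\nu(\bar z)=\overline{u_\nu(z)},\qquad u_\nu(z_1,z_2,-z_3)=Ju_\nu(z)^TJ.$$
Thus the tension field of $u_\nu$ at $\gamma(t)$ is tangent to the common fixed set of the isometries $X\mapsto\bar X$ and $X\mapsto JX^TJ$. This set consists of the $X$ for which $XJ$ is a symmetric rotation, that is, of the point $J$ and the surface $X(\Sph^2)$. Equation \eqref{EL} says that the component of the tension field tangent to this surface vanishes.

\smallskip\noindent\textbf{Step 2.} The functional $\mathcal J$ is nonnegative and finite on the path of $\eta_k$, so it has a minimizer $\nu$ in $H^1_{loc}((0,\pi/2),\Sph^2)$. Replacing each $\nu_j$ by $|\nu_j|$ does not change $\mathcal J$. The exchange of $\nu_1$ and $\nu_3$ preserves $\mathcal G$, and
$$\mathcal F(\nu_1,\nu_2,\nu_3)-\mathcal F(\nu_3,\nu_2,\nu_1)=7s_2(s_1-s_3).$$
So performing the exchange where $\nu_1>\nu_3$ does not increase $\mathcal J$. We may therefore assume that $\nu$ takes values in $\mathsf T$. Being an unconstrained minimizer, $\nu$ is a smooth solution of \eqref{EL}.

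Since $\mathcal J(\nu)<\infty$, we have $\liminf_{t\to\pi/2}\mathcal G(\nu)=0$, and $\mathcal G(\nu)^{1/2}|\nu'|$ is integrable near $\pi/2$. Then $\mathcal G(\nu)^{3/2}$ has bounded variation there, and so $\mathcal G(\nu)\to0$. The only zero of $\mathcal G$ in $\mathsf T$ is $\nu^1$. Hence $\nu(t)\to\nu^1$ as $t\to\pi/2$.

\smallskip\noindent\textbf{Step 3.} We prove that $\nu(t)\to\nu^0$ as $t\to0$. By \eqref{EL}, the derivative of $\mu|\nu'|$ is $\cO(t)$ near $0$. So $\mu|\nu'|$ has a limit at $0$, and this limit vanishes because $\mu|\nu'|^2$ is integrable. It follows that $t|\nu'|\le C$. In the variable $\tau=\log t$, with a dot for $d/d\tau$, we get
$$D_\tau\dot\nu+2\dot\nu=\tfrac12\operatorname{grad}\mathcal F+\cO(e^{2\tau}),\qquad\frac d{d\tau}\big(|\dot\nu|^2-\mathcal F(\nu)\big)=-4|\dot\nu|^2+\cO(e^{2\tau}).$$
Thus $\dot\nu$ is square integrable near $-\infty$ and has bounded derivative, so $\dot\nu\to0$.

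Suppose that $t_j\to0$ and $\nu(t_j)\to\nu^*$. Then $\nu(t_je^\tau)\to\nu^*$ in $C^1_{loc}(\R)$, and the equation shows that $\nu^*\in\mathsf T$ is a critical point of $\mathcal F$ on $\Sph^2$. Take $\psi\in C_c^\infty(\R)$ and a unit vector $v\in T_{\nu^*}\Sph^2$. Let $v_j$ be unit vector fields, parallel along $\nu$, with $v_j(t_j)\to v$. The second variation of $\mathcal J$ in the direction $\psi(\log(t/t_j))v_j$ is nonnegative. Dividing it by $2t_j^2$ and letting $j\to\infty$, we obtain
$$\int_\R\Big(\dot\psi^2+\tfrac12\operatorname{Hess}\mathcal F(\nu^*)[v,v]\,\psi^2\Big)e^{2\tau}d\tau\ge0.$$
The infimum of $\int_\R\dot\psi^2e^{2\tau}d\tau\big/\int_\R\psi^2e^{2\tau}d\tau$ is $1$. Therefore
\begin{equation}\label{hess}
\operatorname{Hess}\mathcal F(\nu^*)[v,v]\ge-2.
\end{equation}

A point of $\Sph^2$ is critical for $\mathcal F$ exactly when $(s_1,s_2,s_3)$ is critical on the open face of the simplex $\{s_j\ge0,\ s_1+s_2+s_3=1\}$ which contains it. There is no interior critical point, since $3-2s_1>0$. On the edge $s_1=0$ we have $\mathcal F=2(s_2-s_3)^2$, and on the edge $s_2=0$ we have $\mathcal F=2-s_1+s_1^2$. The edge $s_3=0$ meets $\mathsf T$ only at $(0,1,0)$. So the critical points in $\mathsf T$ are
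$$\nu^0,\qquad\nu^1,\qquad(0,1,0),\qquad(0,0,1).$$
Along the geodesic $(0,\cos\theta,\sin\theta)$ we have $\mathcal F=2\cos^22\theta$, whose second derivative is $-16$ at the last two points. Along the geodesic $\nu^1\cos\theta+(0,1,0)\sin\theta$ we have $\mathcal F=\frac74-4\theta^2+\cO(\theta^4)$. Thus these three points violate \eqref{hess}, and $\nu^*=\nu^0$.

\smallskip\noindent\textbf{Step 4.} By Steps 2 and 3, $u_\nu$ extends to a continuous map on $\Sph^5$ in the class $k[\eta]$. It has finite energy and is harmonic outside two great spheres of codimensions $2$ and $4$. These have zero capacity, so $u_\nu$ is weakly harmonic on $\Sph^5$. Continuous weakly harmonic maps are smooth (see \cite{He}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
After a translation we may assume that $G$ is connected. For $m=1$ the harmonic maps are the closed geodesics, and every free homotopy class contains one. For $m\ge2$ we lift the map to the universal cover of $G$. This is the Riemannian product of a Euclidean space and of compact simply connected simple groups with bi-invariant metrics. So we may assume that $G$ is simple and simply connected, and that $3\le m\le6$, because $\pi_2(G)=0$.

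A homomorphism between groups with bi-invariant metrics sends geodesics to geodesics, so its composition with a harmonic map is harmonic. Every class in $\pi_m(\SU(2))$ has a harmonic representative, by \cite{S} for $m=3,4$ and by Theorem \ref{thm1} for $m=5,6$. The same holds for $\pi_5(\SU(3))$ by Proposition \ref{su3}. It is then enough to find a homomorphism from $\SU(2)$, or from $\SU(3)$ when $m=5$, which is onto on $\pi_m$. We use the known values of $\pi_m(G)$, collected in \cite{Mim}, and we recall that $\Sp(1)=\SU(2)$, $\mathrm{Spin}(5)=\Sp(2)$ and $\mathrm{Spin}(6)=\SU(4)$.
\smallskip

$\bullet$ For $m=3$, the subgroup $\SU(2)$ of a long root induces an isomorphism \cite{BS}.

$\bullet$ For $m=4,5$, the only nonzero groups are $\pi_4(\Sp(n))\cong\pi_5(\Sp(n))\cong\ZZ/2$ for $n\ge1$ and $\pi_5(\SU(n))\cong\ZZ$ for $n\ge3$. The quotients $\Sp(n)/\Sp(1)$ and $\SU(n)/\SU(3)$ are $6$-connected, so the inclusions induce isomorphisms.

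$\bullet$ For $m=6$, the only nonzero groups are $\pi_6(\SU(2))\cong\ZZ/12$, $\pi_6(\SU(3))\cong\ZZ/6$ and $\pi_6(G_2)\cong\ZZ/3$. Consider the exact sequence
$$\pi_6(\SU(2))\to\pi_6(\SU(3))\to\pi_6(\Sph^5)\to\pi_5(\SU(2))\to\pi_5(\SU(3)).$$
The last arrow goes from $\ZZ/2$ to $\ZZ$, so it is zero. Then the third arrow is an isomorphism between groups of order two, and the first one is onto. Since $G_2/\SU(3)=\Sph^6$ and $\pi_6(G_2)$ is finite, the map $\pi_6(\SU(3))\to\pi_6(G_2)$ is onto as well.
\smallskip

\noindent These cases exhaust all the nonzero groups, and the theorem follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} R. Bott and H. Samelson, \emph{Applications of the theory of Morse to symmetric spaces}, Amer. J. Math. 80 (1958), 964--1029.

\bibitem{dPFK} M. del Pino, P. Felmer and M. Kowalczyk, \emph{Minimality and nondegeneracy of degree-one Ginzburg--Landau vortex as a Hardy's type inequality}, Int. Math. Res. Not. (2004), no. 30, 1511--1527.

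\bibitem{D} W.-Y. Ding, \emph{Harmonic Hopf constructions between spheres}, Internat. J. Math. 5 (1994), 849--860.

\bibitem{DMR} C. E. Dur\'an, A. Mendoza and A. Rigas, \emph{Blakers--Massey elements and exotic diffeomorphisms of $S^6$ and $S^{14}$ via geodesics}, Trans. Amer. Math. Soc. 356 (2004), 5025--5043.

\bibitem{EF} J. Eells and M. J. Ferreira, \emph{On representing homotopy classes by harmonic maps}, Bull. London Math. Soc. 23 (1991), 160--162.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. 86 (1964), 109--160.

\bibitem{FHW} Y. Fu, M.-C. Hong and W. Wang, \emph{Harmonic self-maps of round spheres in every degree}, arXiv:2612.28851.

\bibitem{G} A. Gastel, \emph{Torus equivariant harmonic maps between spheres}, Topology 41 (2002), 213--227.

\bibitem{GMMS} Q. Guo, M. Magliaro, L. Mari and A. Savas-Halilaj, \emph{Every homotopy class of maps $\Sph^3\to\Sph^2$ has a harmonic representative}, arXiv:2612.47038.

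\bibitem{HL} F. B. Hang and F. H. Lin, \emph{Static theory for planar ferromagnets and antiferromagnets}, Acta Math. Sin. (Engl. Ser.) 17 (2001), 541--580.

\bibitem{HR} \emph{Harmonic representatives on round spheres}, preprint, arXiv:2612.31248.

\bibitem{He} F. H\'elein, \emph{Harmonic maps, conservation laws and moving frames}, 2nd ed., Cambridge University Press, 2002.

\bibitem{HPSS} E. Hirst, D. Platt, H. N. S\'a Earp and J. Stein, \emph{Numerical verification for harmonic maps: counterexamples to Eells' conjecture}, arXiv:2611.17697.

\bibitem{LR} F. H. Lin and T. Rivi\`ere, \emph{Complex Ginzburg--Landau equations in high dimensions and codimension two area minimizing currents}, J. Eur. Math. Soc. 1 (1999), 237--311.

\bibitem{LW} F. H. Lin and J. Wei, \emph{Traveling wave solutions of the Schr\"odinger map equation}, Comm. Pure Appl. Math. 63 (2010), 1585--1621.

\bibitem{Mim} M. Mimura, \emph{Homotopy theory of Lie groups}, in Handbook of Algebraic Topology, North-Holland, 1995, 951--991.

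\bibitem{Mir} P. Mironescu, \emph{On the stability of radial solutions of the Ginzburg--Landau equation}, J. Funct. Anal. 130 (1995), 334--344.

\bibitem{PR} T. P\"uttmann and A. Rigas, \emph{Presentations of the first homotopy groups of the unitary groups}, Comment. Math. Helv. 78 (2003), 648--662.

\bibitem{R} A. Ratto, \emph{Harmonic maps of spheres and the Hopf construction}, Topology 28 (1989), 379--388.

\bibitem{S} R. T. Smith, \emph{Harmonic mappings of spheres}, Amer. J. Math. 97 (1975), 364--385.

\bibitem{T} H. Toda, \emph{Composition methods in homotopy groups of spheres}, Ann. of Math. Stud. 49, Princeton University Press, 1962.

\bibitem{X} S. Xiong, \emph{Harmonic representatives of every Hopf class}, arXiv:2612.50505.

\bibitem{Y} S.-T. Yau, \emph{Problem section}, in Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton University Press, 1982, 669--706.

\end{thebibliography}

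\end{document}
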